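\documentclass[11pt, leqno]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\qed{\hfill $\square$}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{\bf \Large Pseudolocality in Ricci Flow without Curvature Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a pseudolocality theorem for Ricci flow which assumes nothing about
curvature, either initially or along the flow. The scalar curvature bound in
Perelman's theorem is replaced by an almost Euclidean upper bound for the
volumes of balls, and the isoperimetric inequality may then be replaced by
Gromov--Hausdorff flatness. As a consequence, Ricci flow can be started from
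any compact length space whose distance and measure are asymptotically
Euclidean at small scales, uniformly in the point.
\end{abstract}

\noindent \textbf{1 Introduction}. Perelman's pseudolocality theorem
\cite[Section 10.1]{Pe} says that Ricci flow cannot quickly create large
curvature in an almost Euclidean region. Here are three ways in which a ball
$B(x_0,r_0)$ in a complete Riemannian $n$-manifold can be almost Euclidean.
We write $B^n(r)$ for the ball of radius $r$ in $\R^n$ and $\omega_n r^n$ for
its volume.
\begin{itemize}
\item[$(I_\delta)$]
$\operatorname{Area}(\partial\Omega)^n\geq(1-\delta)n^n\omega_n
\Vol(\Omega)^{n-1}$ for all $C^1$ domains $\Omega\subset B(x_0,r_0)$.
\item[$(G_\delta)$] $d_{GH}(B(x,r),B^n(r))\leq\delta r$ for all
$x\in B(x_0,r_0)$ and $0<r\leq r_0$.
\item[$(V_\delta)$] $\Vol B(x,r)\leq(1+\delta)\omega_nr^n$ for all
$x\in B(x_0,r_0)$ and $0<r\leq r_0$.
\end{itemize}
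Manifolds are connected and $n\geq2$. A Ricci flow $g(t)$ is called complete
if every $g(t)$ is complete, and $d_t$, $B_t$, $\Vol_t$, $\inj_t$ refer to
$g(t)$.

\begin{theorem}\label{thm P} (Perelman)
Given $n$ and $\alpha>0$, there exist $\delta,\epsilon>0$ such that the
following holds. Let $(M^n,g(t))$, $t\in[0,T]$, be a complete smooth Ricci
flow. If at $t=0$ the ball $B_0(x_0,r_0)$ satisfies $(I_\delta)$ and has
scalar curvature at least $-r_0^{-2}$, then
$|\Rm|(x_0,t)\leq\alpha t^{-1}+(\epsilon r_0)^{-2}$ for
$0<t\leq\min\{T,(\epsilon r_0)^2\}$.
\end{theorem}
Perelman treated closed manifolds, Chau, Tam and Yu \cite{CTY} complete flows
of bounded curvature, and Huang and Peng
\cite[Theorem 1.1 and Corollary 5.1]{HP} all complete flows.

In \cite[Section 10.3]{Pe} Perelman states a companion estimate and asks
whether its volume hypothesis is needed. Lu \cite{Lu} proved the estimate in
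the following form. If a complete flow of bounded curvature has
$|\Rm|(\cdot,0)\leq r^{-2}$ on $B_0(x,r)$ and $\Vol_0B_0(x,r)\geq vr^n$,
then $|\Rm|(x,t)\leq(\epsilon r)^{-2}$ for $t\leq(\epsilon r)^2$, where
$\epsilon=\epsilon(n,v)>0$. He also showed that the volume hypothesis cannot
be omitted. So curvature cannot take the place of volume. We will show that in
Theorem \ref{thm P} volume can take the place of curvature.

\begin{theorem}\label{thm main}
Given $n$ and $\alpha\in(0,1)$, there exist $\delta,\epsilon>0$ such that the
following holds. Let $(M^n,g(t))$, $t\in[0,T]$, be a complete smooth Ricci
flow. Assume that at $t=0$ the ball $B_0(x_0,r_0)$ satisfies $(V_\delta)$ and
one of $(I_\delta)$, $(G_\delta)$. Then for
$0<t\leq\min\{T,(\epsilon r_0)^2\}$ and $x,y\in B_0(x_0,r_0/20)$ we have
\begin{equation}\label{eq main}
\begin{gathered}
|\Rm|(x,t)\leq\frac{\alpha}{t},\qquad \inj_t(x)\geq\frac{\sqrt t}{\alpha},\\
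|d_t(x,y)-d_0(x,y)|\leq\alpha\big(d_0(x,y)+\sqrt t\,\big).
\end{gathered}
\end{equation}
Moreover $B_t(x_0,\epsilon r_0)\subset B_0(x_0,r_0/20)$.
\end{theorem}

The hypotheses involve no derivative of the metric. They persist under small
bi-Lipschitz changes, which can make the scalar curvature arbitrarily
negative. The earlier estimates of this type known to us are of two kinds.
Those of the first kind assume something about curvature: a Ricci lower bound
(Tian and Wang \cite{TW}), a bound for the entropy, which contains the scalar
curvature (Wang \cite{Wa}, and \cite{HP}), or smallness of $\Rm$ in $L^{n/2}$
(see Martens \cite{Ma}). Those of the second kind assume that the metric is
close to a smooth background, either in $L^\infty$ (Simon \cite{Si}, Koch and
Lamm \cite{KL}) or in $W^{1,n}$ together with a bi-Lipschitz bound (Chu and
Lee \cite{CL}). Conditions $(V_\delta)$ and $(G_\delta)$ give no bi-Lipschitz
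charts with any controlled constant; see Example 2. Theorem \ref{thm main}
does not contain Theorem \ref{thm P}, whose hypotheses do not control
distances \cite{LNN}.

We deduce two existence theorems.

\begin{theorem}\label{thm exist}
Given $n$ and $\alpha\in(0,1)$, there exist $\delta,\epsilon>0$ such that the
following holds. Let $(M^n,g_0)$ be complete, and assume that every ball of
radius $r_0$ satisfies $(V_\delta)$ and one of $(I_\delta)$, $(G_\delta)$.
Then there is a complete Ricci flow $g(t)$, $t\in[0,(\epsilon r_0)^2]$, with
$g(0)=g_0$ which satisfies (\ref{eq main}) for all $x,y\in M$. Every complete
Ricci flow starting from $g_0$ agrees with it on their common time interval.
\end{theorem}

For a compact length space $(X,d_0)$ with a Borel measure $\mu$ let
\[
\theta(r)\doteqdot\sup_{x\in X,\ 0<s\leq r}\left(
\frac{d_{GH}(B(x,s),B^n(s))}{s}
+\left|\frac{\mu(B(x,s))}{\omega_ns^n}-1\right|\right).
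\]

\begin{theorem}\label{thm metric}
Given $n$ and $\alpha\in(0,1)$, there exist $\delta,\epsilon>0$ such that the
following holds. If $\theta(r_0)\leq\delta$, then $X$ carries a smooth
structure and a Ricci flow $g(t)$, $t\in(0,(\epsilon r_0)^2]$, which satisfies
(\ref{eq main}) for all $x,y\in X$. If also $\theta(r)\to0$ as $r\to0$, then
the flow can be chosen so that $d_t\to d_0$ and $t|\Rm|\to0$ uniformly as
$t\to0$.
\end{theorem}

By the Bishop--Gromov inequality and the volume rigidity theorem of
\cite{DG}, the last statement applies to every compact noncollapsed
$\operatorname{RCD}(K,n)$ space whose tangent cones are all Euclidean.
Theorem \ref{thm metric} is a counterpart of Hershkovits' mean curvature flow
of Reifenberg sets \cite{He}. No volume condition is needed there, but Example
1 shows that for Ricci flow one is.

Entropy is of no use at $t=0$ under our hypotheses, and we argue as follows.
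The volume bound forces distance coordinates to be almost isometric, at all
scales, around the points of a set $E$ of almost full measure. This is an
intrinsic version of an idea from Semmes' work on chord-arc surfaces
\cite{Se}. We evolve these functions by the heat equation. They remain
coordinates on the sawtooth region $d_0(\cdot,E)\leq C\sqrt t$, where the flow
becomes a Ricci--DeTurck flow close to the Euclidean metric and obeys an $L^2$
estimate (compare \cite{SSS}). The error caused by cutting off this region is
bounded by the volume of the complement of $E$. Theorem \ref{thm P} is used
once, for a metric which is smoothly close to the Euclidean one.

Section 2 proves Theorem \ref{thm main} from four lemmas, and Section 3 proves
the lemmas. Theorems \ref{thm exist} and \ref{thm metric} are proved in
Section 4. Section 5 contains the examples.

\vskip .2cm
\noindent \textbf{2 Proof of Theorem \ref{thm main}}.
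Throughout, $C$ denotes constants depending only on $n$, and
$\Box=\partial_t-\Delta_{g(t)}$. Let $\beta\in(0,\frac12]$ and $t>0$. We call
$(x,t)$ {\em $\beta$-regular} if $|\Rm|(x,t)\leq\beta/t$,
$\inj_t(x)\geq\sqrt t/\beta$, and
\[
|d_t(x,y)-d_0(x,y)|\leq\beta\sqrt t
\quad\text{whenever }\min\{d_0(x,y),d_t(x,y)\}\leq\sqrt t/\beta .
\]
If all points of $B_0(x,r)\times\{t\}$ are $\beta$-regular and
$m\doteqdot\min\{d_0(x,y),d_t(x,y)\}$, then
\begin{equation}\label{eq chain}
|d_t(x,y)-d_0(x,y)|\leq\beta(m+\sqrt t\,)
\quad\text{provided }m+\sqrt t\leq r/2 .
\end{equation}
To see this, cut a geodesic realizing $m$ into at most $m/\sqrt t+1$ pieces of
length at most $\sqrt t$. Changing to the other metric increases the distance
between the ends of a piece by at most $\beta\sqrt t$, as long as its first
end lies in $B_0(x,r)$. By induction all the ends do.

\begin{proposition}\label{prop}
Given $n$ and $\beta\in(0,\frac12]$, there exist $\delta,\epsilon>0$ such that
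the following holds. If $(M^n,g(t))$, $t\in[0,T]$, is a complete smooth Ricci
flow and $B_0(x_0,r_0)$ satisfies $(V_\delta)$ and $(G_\delta)$ at $t=0$, then
$(x_0,t)$ is $\beta$-regular for $0<t\leq\min\{T,(\epsilon r_0)^2\}$.
\end{proposition}

\noindent \textbf{Proof of Theorem \ref{thm main}}.
Let $\delta',\epsilon'$ be given by Proposition \ref{prop} for
$\beta=\min\{\alpha,\frac12\}$. There are $\delta,c>0$ such that
$B_0(x,cr_0)$ satisfies $(V_{\delta'})$ and $(G_{\delta'})$ for every
$x\in B_0(x_0,r_0/2)$. This is obvious if $(G_\delta)$ is assumed, and it
follows from Lemma \ref{lem iso} if $(I_\delta)$ is assumed. Let
$\epsilon=\min\{c\epsilon',\frac1{100}\}$. Then all points of
$B_0(x_0,r_0/2)$ are $\beta$-regular at the times in question, and
(\ref{eq chain}) with $r=2r_0/5$ gives the statements about distances. \qed

\vskip .1cm
\noindent \textbf{Proof of Proposition \ref{prop}}.
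A constant $\eta=\eta(n)\leq\frac14$ will be fixed in Step 2. Let $\beta_0$ be
the constant which Lemma \ref{lem coord} assigns to it. We may assume that
$\beta\leq\beta_0$ and $r_0=1$. If the proposition fails, there are
$\delta_i\to0$, $t_i\to0$ and flows $(M_i,g_i(t))$ such that $B_0(x_{0i},1)$
satisfies $(V_{\delta_i})$ and $(G_{\delta_i})$, but $(x_{0i},t_i)$ is not
$\beta$-regular. Let $A_i\doteqdot1/(10\sqrt{t_i})$.

\textbf{Claim A}. There is a point
$(p_i,s_i)\in B_0(x_{0i},\frac12)\times(0,t_i]$ which is not $\beta$-regular,
while all points of $B_0(p_i,A_i\sqrt{s_i})\times(0,s_i/2]$ are
$\beta$-regular.

\textbf{Proof of Claim A}. Start with $(x_{0i},t_i)$. If the current point
$(x,t)$ does not work, replace it by a point of
$B_0(x,A_i\sqrt t)\times(0,t/2]$ which is not $\beta$-regular. The total
displacement is at most $A_i\sqrt{t_i}\sum_{k\geq0}2^{-k/2}<\frac12$. Since
$g_i$ is smooth up to $t=0$, all points of the compact set
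$\overline B_0(x_{0i},\frac12)$ are $\beta$-regular at all sufficiently small
times. Hence the process stops. \qed

\vskip .1cm
Rescale parabolically so that $s_i=2$. Choose $R_i\to\infty$ slowly and let
$\sigma_i\doteqdot R_i^{-n-1}$. Then for large $i$:

\noindent (i) All points of $B_0(p_i,100R_i)\times(0,1]$ are $\beta$-regular.

\noindent (ii) $B_0(p_i,100R_i)$ satisfies the hypotheses of Lemma
\ref{lem pieces} with $\sigma=\sigma_i$.

\noindent (iii) $(p_i,2)$ is not $\beta$-regular.

\noindent We will contradict (iii). The index $i$ is often omitted.

\vskip .1cm
{\em Step 1 (Coordinates on a sawtooth region)}.
Lemma \ref{lem pieces} gives a map $f=(f^1,\dots,f^n):M\to\R^n$ with
$1$-Lipschitz components and $f(p)=0$, and a closed set
$E\subset\overline B_0(p,R_i)$, such that
\begin{gather}
\Vol_0(B_0(p,R_i)\setminus E)\leq\sigma_iR_i^n\to0,\label{eq small}\\
\big|\,|f(z)-f(w)|-d_0(z,w)\big|\leq\sigma_i\max\{d_0(y,z),d_0(y,w)\}
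\label{eq flat}
\end{gather}
for all $y\in E$ and $z,w\in B_0(p,R_i)$. It also gives
\begin{equation}\label{eq lower}
\Vol_0B_0(x,s)\geq\tfrac12\omega_ns^n
\quad\text{for }x\in B_0(p,R_i),\ s\leq R_i .
\end{equation}
Let $D\doteqdot d_0(\cdot,E)$. By (\ref{eq small}) and (\ref{eq lower}),
\begin{equation}\label{eq dense}
\sup_{B_0(p_i,R)}D_i\to0\quad\text{for every fixed }R.
\end{equation}
By Lemma \ref{lem heat}, any $1$-Lipschitz function $u_0$ is the initial value
of a solution of $\Box u=0$ on $B_0(p,R_i)\times[0,1]$ with
\begin{equation}\label{eq heat}
|u-u_0|\leq C_0\sqrt t,\qquad|\nabla^ku|\leq C_kt^{(1-k)/2}\quad(k\geq1),
\end{equation}
where $C_k=C_k(n)$. Let $F^a$ and $u$ be such solutions with initial values
$f^a$ and $D$. Define the matrices
\[
G^{ab}\doteqdot\langle\nabla F^a,\nabla F^b\rangle_{g(t)},\qquad
H\doteqdot G-I .
\]
Fix $R\geq1$, let $L\doteqdot2C_0+2$, and let
\[
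W\doteqdot\{(y,t)\in B_0(p,R)\times(0,1]:\ D(y)<(L+1)\sqrt t\,\}.
\]
Suppose $(y,t)\in W$ and $z,w\in B_0(y,\sqrt t/\beta_0)$. Using a point of $E$
nearest to $y$, we see that the left side of (\ref{eq flat}) is at most
$\sigma_i(L+1+\beta_0^{-1})\sqrt t$, which is at most $\beta_0\sqrt t$ for
large $i$. Hence Lemma \ref{lem coord} gives
\begin{equation}\label{eq eta}
|H|\leq\eta\quad\text{on }W\text{ for large }i.
\end{equation}

{\em Step 2 (Energy inequality)}.
By (\ref{eq eta}), $(F^1,\dots,F^n,t)$ are local coordinates near each point
of $W$. Denote their coordinate vector fields by $\partial_a$ and
$\partial_\tau$. These fields are defined on all of $W$, and they preserve the
density
\[
dx\doteqdot|dF^1\wedge\dots\wedge dF^n|=\sqrt{\det G}\;d\Vol_t .
\]
So we can integrate by parts in $W$, although $F$ need not be injective. Since
$\Box F=0$, on functions we have
\[
\partial_\tau=\partial_t-(\Delta F^a)\partial_a,\qquad
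\Box=\partial_\tau-G^{ab}\partial_a\partial_b .
\]
Along Ricci flow the Ricci terms in Bochner's formula cancel, so
\[
\Box H^{ab}=-2\langle\nabla^2F^a,\nabla^2F^b\rangle .
\]
In our coordinates the metric is $G^{-1}$, and the components of
$-\nabla^2F^a$ are its Christoffel symbols. Hence
$|\partial_\tau H-G^{ab}\partial_a\partial_bH|\leq C|\partial H|^2$.
If $\zeta$ is smooth and its support meets each slab $\{t_0\leq t\leq1\}$,
$t_0>0$, in a compact subset of $W$, we obtain
\begin{align*}
\frac{d}{dt}\int|H|^2\zeta^2dx\leq\int\Big(&
\big(-\tfrac32+C|H|\big)\zeta^2|\partial H|^2\\
&+C|\zeta|\,|\partial\zeta|\,|H|\,|\partial H|
+2|H|^2|\zeta\,\partial_\tau\zeta|\Big)dx .
\end{align*}
Here $C$ does not depend on $\eta\leq\frac14$. We fix $\eta$ so that
$C\eta\leq\frac12$. Then
\begin{equation}\label{eq energy}
\frac{d}{dt}\int|H|^2\zeta^2dx\leq
C\int|H|^2\big(|\partial\zeta|^2+|\zeta\,\partial_\tau\zeta|\big)dx .
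\end{equation}

Let $\phi\in C_c^\infty(\R^n)$. By (\ref{eq dense}) and (\ref{eq flat}),
$|f|\geq\frac12d_0(p,\cdot)-1$ on $B_0(p,R_i)$ for large $i$. So we can choose
$R$, depending only on $n$ and $\phi$, such that $\phi(F)$ vanishes outside
$B_0(p,R-1)$ at all times. Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on
$(-\infty,C_0+1]$ and to $0$ on $[C_0+2,\infty)$. We take
\[
\chi\doteqdot\psi(u/\sqrt t\,),\qquad\zeta\doteqdot\phi(F)\chi .
\]
By (\ref{eq heat}), $\chi=1$ where $D\leq\sqrt t$, $\chi=0$ where
$D\geq L\sqrt t$, and $|\partial\chi|^2+|\partial_\tau\chi|\leq C/t$ on $W$.
Also $\partial_\tau(\phi(F))=0$. Thus (\ref{eq energy}) gives
\begin{equation}\label{eq energy2}
\frac{d}{dt}\int|H|^2\phi(F)^2\chi^2dx\leq
C\int|H|^2|\partial\phi|^2(F)\,\chi^2dx+\frac{C_\phi}{t}\Vol_t(S_t),
\end{equation}
where $S_t\doteqdot B_0(p,R)\cap\{\sqrt t\leq D\leq L\sqrt t\}$ and $C_\phi$
denotes constants depending only on $n$ and $\phi$.

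\vskip .1cm
{\em Step 3 (The error terms)}.
For any Borel set $S\subset B_0(p,R)$ and $t\in(0,1]$,
\begin{equation}\label{eq cover}
\Vol_t(S)\leq C\Vol_0\{x:\ d_0(x,S)<\sqrt t/2\}.
\end{equation}
Indeed, let $\{y_j\}$ be a maximal $\sqrt t$-separated subset of $(S,d_0)$.
By (i) the balls $B_t(y_j,2\sqrt t)$ cover $S$, and by volume comparison each
has $g(t)$-volume at most $Ct^{n/2}$. The balls $B_0(y_j,\sqrt t/2)$ are
disjoint, and by (\ref{eq lower}) each has $g(0)$-volume at least
$t^{n/2}/C$. This proves (\ref{eq cover}).

The $\sqrt t/2$-neighborhood of $S_t$ lies in
$B_0(p,R+1)\cap\{\sqrt t/2\leq D\leq(L+1)\sqrt t\}$. This set misses $E$. A
given point outside $E$ belongs to it only for $t$ in an interval of
$dt/t$-measure $2\log(2L+2)$. So Fubini's theorem and (\ref{eq small}) give
\begin{equation}\label{eq lateral}
\int_0^1\Vol_t(S_t)\frac{dt}{t}\leq C\Vol_0(B_0(p,R_i)\setminus E)\to0 .
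\end{equation}

Next fix $i$ and let $t\to0$. Then $\chi$ tends pointwise to the
characteristic function of $E$, while $H$ stays bounded and $F(\cdot,t)\to f$
in $W^{1,2}$ by Lemma \ref{lem heat}. At a point $y\in E\cap B_0(p,R)$ where
$f$ is differentiable, (\ref{eq flat}) with $z=y$ shows that the singular
values of $df$ lie in $[1-\sigma_i,1+\sigma_i]$. Hence
\begin{equation}\label{eq initial}
\limsup_{t\to0}\int|H|^2\phi(F)^2\chi^2dx\leq C_\phi\sigma_i^2 .
\end{equation}

{\em Step 4 (The limit is Euclidean)}.
By (i), (\ref{eq chain}) and Hamilton's compactness theorem \cite{Ha}, a
subsequence of $(M_i,g_i(t),p_i)$ converges smoothly to a flow
$(M_\infty,g_\infty(t),p_\infty)$, $t\in(0,1]$. It is complete at $t=1$ and
has $|\Rm|\leq\beta/t$, so it is complete at all times. We identify compact
subsets of $M_\infty$ with their images in $M_i$. By (\ref{eq chain}) with
$t=1$, the balls $B_0(p_i,R)$ lie in a fixed compact set, and each compact set
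lies in such balls. By (\ref{eq heat}) we may assume that $F_i\to F_\infty$
smoothly.

By (\ref{eq dense}) and (\ref{eq eta}), $|H_\infty|\leq\eta$ everywhere. Since
$g_\infty(t)$ is complete, $F_\infty(\cdot,t):M_\infty\to\R^n$ is a covering
map, hence a diffeomorphism. We use it to regard $H_\infty$ as a function on
$\R^n\times(0,1]$.

Now integrate (\ref{eq energy2}) in time, use (\ref{eq lateral}) and
(\ref{eq initial}), and let $i\to\infty$. For fixed $t$ we have $\chi_i=1$ on
$B_0(p_i,R)$ for large $i$. Dominated convergence applies because
$\Vol_tB_0(p_i,R)\leq C(R+1)^n$ by (\ref{eq cover}). We get
\[
\int_{\R^n}|H_\infty|^2(x,t)\,\phi^2dx\leq
C\int_0^t\int_{\R^n}|H_\infty|^2(x,s)\,|\partial\phi|^2dx\,ds .
\]
Since $H_\infty$ is bounded and $C$ does not depend on $\phi$, this holds also
for $\phi=e^{-|x|}$. Then Gronwall's inequality gives $H_\infty=0$.

So each $F_\infty(\cdot,t)$ is an isometry onto $\R^n$, and
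$\partial_tF_\infty=\Delta F_\infty=0$. Thus the limit is the static flow on
$\R^n$, and we may take $F_\infty$ to be the identity. Since
$|f_i-F_i(\cdot,t)|\leq C\sqrt t$ for every $t$, the maps $f_i$ converge
locally uniformly to the identity. By (\ref{eq flat}) and (\ref{eq dense}),
\begin{equation}\label{eq d0}
d_{g_i(0)}(z,w)\to|z-w|\quad\text{locally uniformly.}
\end{equation}

{\em Step 5 (From $t=1$ to $t=2$)}.
Fix a compact set $K\subset\R^n$ and $\alpha'>0$, and let $\epsilon'$ be the
corresponding constant in Theorem \ref{thm P}. Fix any $r\geq2/\epsilon'$.
Since $g_i(\frac12)$ converges smoothly to the Euclidean metric, for large $i$
we can apply Theorem \ref{thm P}, starting at time $\frac12$, to all balls of
radius $r$ centered in $K$. It gives
$|\Rm_{g_i}|\leq2\alpha'+(\epsilon'r)^{-2}$ on $K\times[1,2]$. As $\alpha'$
and $r$ are arbitrary, the curvature tends to zero uniformly on
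$K\times[\frac12,2]$. By Shi's estimates \cite{Sh}, $g_i(2)$ converges
smoothly to the Euclidean metric.

Hence $|\Rm|(p_i,2)\to0$ and $\inj_2(p_i)\to\infty$. The points $y$ with
$\min\{d_0(p_i,y),d_2(p_i,y)\}\leq\sqrt2/\beta$ lie in a fixed compact set, on
which $d_2-d_0\to0$ uniformly by (\ref{eq d0}). So $(p_i,2)$ is
$\beta$-regular for large $i$, contrary to (iii). \qed

\vskip .2cm
\noindent \textbf{3 Proof of four technical lemmas}.
The first two lemmas concern a single complete Riemannian manifold. The end of
the next proof is related to the theorem of Carron and Tewodrose \cite{CT}
that a space with the Euclidean heat kernel is Euclidean.

\begin{lemma}\label{lem iso}
Given $n$ and $\delta'>0$, there exist $\delta,c\in(0,\frac14)$ such that if
$B(x_0,r_0)$ satisfies $(V_\delta)$ and $(I_\delta)$, then
$d_{GH}(B(x,r),B^n(r))\leq\delta'r$ for all $x\in B(x_0,\frac34r_0)$ and
$r\leq cr_0$.
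\end{lemma}

\noindent {\sl Proof.}
By scaling it suffices to show the following. If $B(p_k,R_k)\subset M_k$
satisfies $(V_{\delta_k})$ and $(I_{\delta_k})$, where $\delta_k\to0$ and
$R_k\to\infty$, then a subsequence of $(M_k,p_k)$ converges to $\R^n$.

Integrating the isoperimetric inequality gives
$\Vol B(x,r)\geq(1-\delta_k)\omega_nr^n$ for balls inside $B(p_k,R_k)$. So a
subsequence converges in the pointed measured Gromov--Hausdorff sense to a
proper geodesic space $(X,d,\mu)$ with
\begin{equation}\label{eq uniform}
\mu(B(x,r))=\omega_nr^n\quad\text{for all }x\in X,\ r>0 .
\end{equation}

Let $x_k\to x$ and $y_k\to y$, where $x,y\in X$, and let $\rho=d(x_k,\cdot)$.
Let $u$ be a Lipschitz function with compact support in $B(p_k,R_k/2)$, and
let $u^*$ be the symmetric decreasing rearrangement of $|u|$ on $\R^n$. With
$\kappa_k=(1-\delta_k)^{2/n}$ we have
\[
\int|\nabla u|^2\geq\kappa_k\int_{\R^n}|\nabla u^*|^2dz,\qquad
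\int\rho^2u^2\geq\kappa_k\int_{\R^n}|z|^2(u^*)^2dz .
\]
The first is the P\'olya--Szeg\H{o} inequality, which follows from
$(I_{\delta_k})$. The second follows from $(V_{\delta_k})$, because each
superlevel set $A$ of $u^2$ satisfies
\[
\int_A\rho^2\geq\int_0^\infty2r\big(\Vol A-(1+\delta_k)\omega_nr^n\big)_+dr
=(1+\delta_k)^{-2/n}\int_{A^*}|z|^2dz .
\]
For $a>0$ the lowest eigenvalue of $-\Delta+a^2|z|^2$ on $\R^n$ is $na$. Hence
the bilinear form
\[
Q_k(u,v)\doteqdot\int\langle\nabla u,\nabla v\rangle
+(a^2\rho^2-\kappa_kna)uv
\]
is positive semidefinite on such functions.

Let $b>0$. Let $u_k$ and $v_k$ be the products of $e^{-a\rho^2/2}$ and
$e^{-b\,d(y_k,\cdot)^2/2}$ with a $1$-Lipschitz cutoff function supported in
$B(p_k,R_k/2)$ and equal to $1$ on $B(p_k,R_k/4)$. By $(V_{\delta_k})$ the
tails of all integrals below are uniformly small, and $Q_k(v_k,v_k)$ is
bounded. Since $|\nabla\rho|=1$ almost everywhere, (\ref{eq uniform}) gives
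\[
Q_k(u_k,u_k)\to\int_{\R^n}(2a^2|z|^2-na)e^{-a|z|^2}dz=0 .
\]
By the Cauchy--Schwarz inequality $Q_k(u_k,v_k)\to0$. The same holds with the
roles of $(x,a)$ and $(y,b)$ exchanged. When we subtract the two statements
the gradient terms cancel, and we are left with
\[
\int_X\big(a^2d(x,\cdot)^2-na-b^2d(y,\cdot)^2+nb\big)\,
e^{-a\,d(x,\cdot)^2/2-b\,d(y,\cdot)^2/2}\,d\mu=0 .
\]

Let $K_s(x,y)=(4\pi s)^{-n/2}e^{-d(x,y)^2/4s}$ and
$P(s,t)=\int_XK_s(x,\cdot)K_t(y,\cdot)\,d\mu$. For $a=1/2s$ and $b=1/2t$ the
last identity says that $\partial_sP=\partial_tP$. So $P$ depends only on
$s+t$. By (\ref{eq uniform}), $K_s(x,\cdot)\mu$ is a probability measure which
concentrates at $x$ as $s\to0$. Therefore
\[
\int_XK_s(x,\cdot)K_t(y,\cdot)\,d\mu=K_{s+t}(x,y).
\]
Taking $s=t$ we see that $e^{-\lambda d^2}$ is a positive semidefinite kernel
for every $\lambda>0$. By Schoenberg's theorem \cite{Sc} this means that $X$
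embeds isometrically in a Hilbert space. The image is closed, and it is convex
because $X$ is geodesic. By (\ref{eq uniform}) it has dimension $n$, so it is
a convex subset of $\R^n$ with nonempty interior, and $\mu$ is Lebesgue
measure on it. A boundary point would violate (\ref{eq uniform}). Hence
$X=\R^n$. \qed

\vskip .1cm
We write $|A|$ for the Lebesgue measure of $A\subset\R^n$. The {\em
distortion} of a map $f$ on a set is the supremum of
$\big|\,|f(z)-f(w)|-d(z,w)\big|$ over $z,w$ in that set. Step 3 below uses the
rigidity of volume preserving $1$-Lipschitz maps, as in Burago and Ivanov
\cite{BI}.

\begin{lemma}\label{lem pieces}
Given $n$ and $\sigma>0$, there is $\delta>0$ such that the following holds.
If $B(p,100r)$ satisfies $(V_\delta)$ and $(G_\delta)$, then there are a map
$f:M\to\R^n$ with $1$-Lipschitz components and $f(p)=0$, and a closed set
$E\subset\overline B(p,r)$, such that
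$\Vol(B(p,r)\setminus E)\leq\sigma r^n$ and
\[
\big|\,|f(z)-f(w)|-d(z,w)\big|\leq\sigma\max\{d(y,z),d(y,w)\}
\]
for all $y\in E$ and $z,w\in B(p,r)$. Moreover
$\Vol B(x,s)\geq\frac12\omega_ns^n$ for $x\in B(p,r)$ and $s\leq r$.
\end{lemma}

\noindent {\sl Proof.} Assume $r=1$.

{\em Step 1 (Distance coordinates are almost onto)}.
Let $x\in B(p,100)$ and $s\leq100$. By $(G_\delta)$ there is a map
$h:B(x,s)\to\R^n$ of distortion at most $3\delta s$. The functions
$\inf_{z\in B(x,s)}(h^a(z)+d(\cdot,z))$ are $1$-Lipschitz on $M$ and lie
within $3\delta s$ of $h^a$ on $B(x,s)$. After a translation they define a map
$f_{x,s}$ with $f_{x,s}(x)=0$ and distortion at most $C\delta s$ on
$\overline B(x,s)$. In particular $|f_{x,s}|\geq(1-C\delta)s$ on
$\partial B(x,s)$. So the mod $2$ degree of $f_{x,s}$ on $B(x,s)$ is defined
and constant over $B^n((1-C\delta)s)$.

This degree is $1$. Indeed, if $\delta$ is small, any two maps from
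$\overline B(x,s/2)$ to $\R^n$ which send $x$ to $0$ and have distortion at
most $C\delta s$ agree within $s/10$ after an orthogonal transformation. (This
follows by compactness, since an isometry between subsets of $\R^n$ extends to
$\R^n$.) By a linear homotopy, $f_{x,s}$ and $f_{x,s/2}$ have the same degree
over $0$ on $B(x,s/2)$. Also $f_{x,s}\neq0$ on $B(x,s)\setminus B(x,s/2)$. So
the degree does not change when $s$ is halved. For very small $s$ the same
comparison with $\exp_x^{-1}$ shows that it is $1$. Hence
\begin{equation}\label{eq onto}
f_{x,s}(B(x,s))\supset B^n((1-C\delta)s).
\end{equation}
By Hadamard's inequality $|\det df_{x,s}|\leq1$, so $f_{x,s}$ does not
increase volume. Thus
\begin{equation}\label{eq twosided}
(1-C\delta)\omega_ns^n\leq\Vol B(x,s)\leq(1+\delta)\omega_ns^n .
\end{equation}

{\em Step 2 (Few balls lose volume)}.
Let $f=f_{p,10}$. Call a ball $B(y,s)$ with $y\in\overline B(p,1)$ and
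$s\leq8$ {\em bad} if it contains a compact set $K$ with
$|f(K)|<\Vol K-\sqrt\delta\,s^n$. For disjoint bad balls $B(y_j,s_j)$ we have
\[
|f(B(p,10))|\leq\Vol B(p,10)-\sqrt\delta\sum_js_j^n .
\]
So (\ref{eq onto}) and $(V_\delta)$ give $\sum_js_j^n\leq C\sqrt\delta$. By
the Vitali covering lemma and $(V_\delta)$, the union $U$ of all bad balls has
volume at most $C\sqrt\delta$. Let $E=\overline B(p,1)\setminus U$.

{\em Step 3 (Rigidity)}.
It remains to show that, for small $\delta$, the distortion of $f$ on
$\overline B(y,s)$ is at most $\sigma s$ whenever $y\in E$ and $s\leq2$.
Suppose this fails along a sequence with $\delta_k\to0$, and rescale so that
$s=1$. The balls $B(y_k,5)$ converge to $B^n(5)$, with $y_k\to0$. By
(\ref{eq twosided}) their volume measures converge to Lebesgue measure on
$B^n(4)$. A subsequence of $f_k-f_k(y_k)$ converges to a map $\Phi$ with
$1$-Lipschitz components.

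Let $K\subset B^n(3)$ be compact and let $\lambda>0$ be small. The
$\lambda$-neighborhood of $K$ corresponds to compact sets
$K_k\subset B(y_k,4)$ with $\liminf\Vol K_k\geq|K|$. For large $k$, the set
$f_k(K_k)-f_k(y_k)$ lies in the $C\lambda$-neighborhood of $\Phi(K)$. Since
$B(y_k,4)$ is not bad, letting $k\to\infty$ and then $\lambda\to0$ gives
\[
|\Phi(K)|\geq|K| .
\]
By the area formula $|\det d\Phi|\geq1$ almost everywhere in $B^n(3)$. The
rows of $d\Phi$ have length at most $1$, so $d\Phi$ is orthogonal and $\Phi$
is $1$-Lipschitz on $B^n(3)$. Now let $|z|,|w|\leq1$ and $2\rho<|z-w|$. The
union of the closed $\rho$-balls about $z$ and $w$ has measure
$2\omega_n\rho^n$, and $\Phi$ maps it into the union of the closed
$\rho$-balls about $\Phi(z)$ and $\Phi(w)$. Hence
$|\Phi(z)-\Phi(w)|\geq2\rho$. So $\Phi$ preserves distances on the closed unit
ball, which is a contradiction. \qed

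\vskip .1cm
The other two lemmas concern the heat equation on a complete Ricci flow.

\begin{lemma}\label{lem heat}
Let $R\geq2n$, and suppose all points of $B_0(p,100R)\times(0,1]$ are
$\frac12$-regular. Let $u_0$ be $1$-Lipschitz with respect to $g(0)$. Then
there is a solution of $\Box u=0$ on $B_0(p,R)\times(0,1]$ which satisfies
(\ref{eq heat}), such that $u(\cdot,t)\to u_0$ in $W^{1,2}$ as $t\to0$.
\end{lemma}

\noindent {\sl Proof.}
Assume $u_0(p)=0$. Cut off $u_0$ outside $B_0(p,50R)$ so that it has compact
support in $B_0(p,100R)$. Solve the heat equation with this initial value and
zero boundary values on a smooth bounded domain containing $B_0(p,100R)$, or
on $M$ if $M$ is compact. Then $|u|\leq100R$, and the initial value is
attained uniformly and in $W^{1,2}$. To prove the gradient bound we may assume
by approximation that $u_0$ is smooth, with $|\nabla u_0|\leq2$ on
$B_0(p,40R)$.

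We have $\operatorname{Ric}\leq(n-1)/t$ on $B_t(p,\sqrt t)$. So
\cite[Lemma 8.3(a)]{Pe} gives $\Box d_t(p,\cdot)\geq-2n/\sqrt t$ outside this
ball, in the barrier sense. Let $\psi:\R\to[0,1]$ be smooth and nonincreasing,
equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let
\[
\xi\doteqdot\psi^2\left(\frac{d_t(p,\cdot)+4n\sqrt t}{10R}\right).
\]
By (\ref{eq chain}), $\xi=1$ on $B_0(p,4R)$ and $\xi=0$ outside $B_0(p,40R)$.
Also $\Box\xi\leq CR^{-2}$ and $|\nabla\xi|^2\leq CR^{-2}\xi$. Since
$\Box|\nabla u|^2=-2|\nabla^2u|^2$, we get
\[
\Box(\xi|\nabla u|^2)\leq-2\xi|\nabla^2u|^2
+4|\nabla\xi||\nabla u||\nabla^2u|+CR^{-2}|\nabla u|^2
\leq C'R^{-2}|\nabla u|^2
\]
with $C'=C'(n)$. As $\Box u^2=-2|\nabla u|^2$, the function
$\xi|\nabla u|^2+C'R^{-2}u^2$ is a subsolution. The maximum principle gives
$|\nabla u|\leq C_1$ on $B_0(p,4R)\times(0,1]$.

For $x\in B_0(p,R)$, on $B_t(x,\sqrt t)\times[t/2,t]$ we have $|\Rm|\leq1/t$
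and $|\nabla u|\leq C_1$. Shi's estimates and interior parabolic estimates
give $|\nabla^ku|(x,t)\leq C_kt^{(1-k)/2}$. In particular
$|\partial_tu|\leq C/\sqrt t$, which integrates to $|u-u_0|\leq C_0\sqrt t$.
\qed

\begin{lemma}\label{lem coord}
Given $n$ and $\eta>0$, there is $\beta_0\in(0,\frac12]$ such that the
following holds. Let $B=B_0(y,\sqrt t/\beta_0)$, and suppose all points of
$B\times(0,t]$ are $\beta_0$-regular. Let $F^1,\dots,F^n$ solve the heat
equation on $B\times(0,t]$ and satisfy (\ref{eq heat}) with initial values
$f^1,\dots,f^n$. If $f$ has distortion at most $\beta_0\sqrt t$ on $(B,d_0)$,
then $G=(\langle\nabla F^a,\nabla F^b\rangle)$ satisfies
$|G-I|(y,t)\leq\eta$.
\end{lemma}

\noindent {\sl Proof.}
The statement is scale invariant, so let $t=1$. Suppose there are
counterexamples with $\beta_0=\beta_k\to0$. By Hamilton's compactness theorem
a subsequence of the flows, based at $y_k$, converges on $(0,1]$ to a complete
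flat flow with infinite injectivity radius, that is, to $\R^n$. By
(\ref{eq heat}) we may assume that $F_k-F_k(y_k,1)$ converges smoothly to a
solution $F$ of the heat equation on $\R^n\times(0,1]$ with
$|\partial_sF|\leq C/\sqrt s$.

Regularity at time $1$ shows that $d_{g_k(0)}$ converges locally uniformly to
the Euclidean distance. So $F(\cdot,s)$ has distortion at most $C\sqrt s$, and
as $s\to0$ it converges uniformly to a Euclidean motion $\Phi$. Then $F-\Phi$
is a bounded solution with zero initial value, so $F=\Phi$. Hence
$G_k(y_k,1)\to I$, a contradiction. \qed

\vskip .2cm
\noindent \textbf{4 Proof of Theorems \ref{thm exist} and \ref{thm metric}}.
If the hypotheses of Theorem \ref{thm main} hold on every ball of radius
$r_0$, then its proof gives (\ref{eq main}) for all $x,y\in M$, because
(\ref{eq chain}) holds with $r=\infty$. Below, $\delta$ and $\epsilon$ are
decreased finitely many times, depending only on $n$ and $\alpha$.

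\vskip .1cm
\noindent \textbf{Proof of Theorem \ref{thm exist}}.
By Lemma \ref{lem iso} and scaling we may assume that all balls of radius $1$
satisfy $(V_\delta)$ and $(G_\delta)$. If $g_0$ has bounded curvature, then
Shi's solution \cite{Sh} exists as long as its curvature stays bounded. By
Theorem \ref{thm main} it exists on $[0,\epsilon^2]$.

Otherwise we use conformal completions, as in Hochard \cite{Ho}. Fix $p\in M$.
For each $k$ choose a smooth function $\lambda\leq1$ with
$|\nabla\lambda|\leq\delta$ which equals $1$ on $B(p,k)$, tends to $-\infty$
at infinity, and has $0$ as a regular value. On the component of
$\{\lambda>0\}$ containing $p$, the metric $g_k=\lambda^{-2}g_0$ is complete
and has bounded curvature. On $B_{g_0}(x,10\lambda(x))$ it is
$(1+C\delta)$-bi-Lipschitz to $\lambda(x)^{-2}g_0$. So all its balls of radius
$\frac12$ satisfy $(V_{C\delta})$ and $(G_{C\delta})$. We obtain flows
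$g_k(t)$, $t\in[0,\epsilon^2]$, which satisfy (\ref{eq main}).

By Lu's theorem quoted in Section 1, together with the bound $\alpha/t$, their
curvatures are bounded on compact subsets of $M\times[0,\epsilon^2]$,
uniformly for large $k$. By Shi's local estimates a subsequence converges
smoothly to a flow $g(t)$ with $g(0)=g_0$. Since $g_k\geq g_0$, the inequality
$d_t\geq(1-\alpha)d_{g_0}-\alpha\sqrt t$ holds for $g_k(t)$ and passes to the
limit. So $g(t)$ is complete.

By Theorem \ref{thm main}, every complete flow starting from $g_0$ satisfies
(\ref{eq main}) up to time $\epsilon^2$. Two complete flows with the same
initial metric and $|\Rm|\leq\alpha/t$ coincide, by Lee
\cite[Theorem 1.1]{Lee} if $M$ is noncompact and by Hamilton's uniqueness
theorem if $M$ is compact. \qed

\vskip .1cm
\noindent \textbf{Proof of Theorem \ref{thm metric}}.
Assume $r_0=1$ and $(n-1)\alpha\leq\frac14$. We use the following result of
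Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite[Theorem 1]{F}; see also
\cite[Appendix 1]{CC}. Suppose all balls of radius $s$ in a compact length
space $X$ are within Gromov--Hausdorff distance $\theta_ss$ of $B^n(s)$, where
$0<\theta_s\leq1/C$. Then there are a closed Riemannian $n$-manifold $M_s$
with $|\Rm|\leq C\theta_ss^{-2}$ and $\inj\geq s/C$, and a map $q_s:X\to M_s$
with $C\theta_ss$-dense image, such that
\begin{equation}\label{eq qi}
|d_{M_s}(q_sx,q_sy)-d_0(x,y)|\leq C\theta_s(d_0(x,y)+s).
\end{equation}
We apply this with $\theta_s\doteqdot\theta(s)+s$. We may take $q_s$ to be
Borel.

We claim that for $s\leq r\leq\delta$, all balls of radius $r$ in $M_s$
satisfy $(V)$ and $(G)$ with constant $C\sqrt{\theta_{2r}}$. For radii $\rho$
below a small multiple of $s$ this follows from comparison geometry. For the
other radii $\rho\leq r$, condition $(G)$ follows from (\ref{eq qi}). To check
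$(V)$ for such a ball $B(z,\rho)$, let $\ell=\sqrt{\theta_s}\,s$ and consider
the set
\[
\{(w,y)\in B(z,\rho)\times X:\ d_{M_s}(w,q_sy)<\ell\}.
\]
Its slice for a given $w$ contains a ball of radius $(1-C\sqrt{\theta_s})\ell$
in $X$, so it has measure at least $(1-C\sqrt{\theta_s})\omega_n\ell^n$. Its
slice for a given $y$ has volume at most $(1+C\theta_s)\omega_n\ell^n$, and it
is empty unless $y$ lies in a fixed ball of radius
$(1+C\sqrt{\theta_s})\rho$. Fubini's theorem proves the claim.

Taking $r=\delta$, Theorem \ref{thm exist} gives flows $g_s(t)$ on $M_s$,
$t\in[0,T]$ with $T=\epsilon^2$, which satisfy (\ref{eq main}) with $\alpha/4$
in place of $\alpha$. Along a sequence $s\to0$ they converge on $(0,T]$ to a
flow $g(t)$ on a closed manifold $M$, which we identify with $M_s$. The
curvature bound gives $d_{g_s(T)}\leq(T/t)^{1/4}d_{g_s(t)}$. Choosing
$\sqrt t=d_{g_s(0)}(z,w)$ we get
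\[
d_{g_s(T)}(z,w)\leq3\,d_{g_s(0)}(z,w)^{1/2}
\quad\text{whenever }d_{g_s(0)}(z,w)\leq\epsilon .
\]
By this and (\ref{eq qi}), a subsequence of $q_s$ converges uniformly to a
continuous surjection $q:X\to M$, and
\[
|d_t(qx,qy)-d_0(x,y)|\leq\alpha(d_0(x,y)+\sqrt t\,).
\]
Letting $t\to0$ shows that $q$ is injective, so it is a homeomorphism. This
proves the first statement.

If $\theta(r)\to0$, then for any $\alpha'>0$ the claim allows us to apply
Theorem \ref{thm main} to $g_s(t)$ with $\alpha'/4$ and a radius $r$ which
does not depend on $s$. As $\theta_s\to0$, the same limit satisfies
(\ref{eq main}) with $\alpha'$ for all small $t$. \qed

\vskip .2cm
\noindent \textbf{5 Two examples}.
None of the three conditions is enough by itself for Theorem \ref{thm main}.
The cigar soliton satisfies $(V_0)$ and hyperbolic space satisfies $(I_0)$ at
all scales, and on neither does $\sup t|\Rm|$ tend to zero as $t\to\infty$.
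The case of $(G_\delta)$ is Example 1. Both examples below are surfaces;
products with $\R^{n-2}$ give examples in all dimensions.

They rest on a separation of scales. Let $g$ be a smooth metric on $\R^2$,
either periodic or Euclidean outside a compact set, which satisfies
$(G_\delta)$ on all balls. Let $g_k$ be $(1+C\beta)$-bi-Lipschitz to $g$, and
suppose $|d_{g_k}-d_g|\leq o(1)(1+d_g)$ as $k\to\infty$. Then $g_k$ satisfies
$(G)$ on all balls with constant $\max\{C'\beta,\delta+o(1)\}$, where $C'$ is
an absolute constant. Indeed, below some fixed radius $g$ is
$(1+\beta)$-bi-Lipschitz to the Euclidean metric, and for larger radii $r$ the
two distances differ by $o(1)r$. The same holds for $(V)$ if $g_k$ and $g$
have the same area form. So starting from a flat metric we can make any finite
number of such changes and keep the constant below $2C'\beta$.

\vskip .1cm
\textbf{Example 1}. {\em For all $\delta,\alpha>0$ there is a periodic metric
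on $\R^2$ which satisfies $(G_\delta)$ on all balls, and whose Ricci flow has
$\sup t|\Rm|>\alpha$.}

First, there is a smooth periodic metric $w|dx|^2$ whose flow has
$\sup t|\Rm|>\alpha$. If not, take such metrics agreeing with the cigar on
larger and larger discs. As in the proof of Theorem \ref{thm exist}, their
flows subconverge to a flow with $|\Rm|\leq\alpha/t$ for all $t>0$ which
starts from the cigar. It is complete by \cite[Lemma 8.3(b)]{Pe}. By
\cite{Lee} it is the cigar soliton, whose curvature does not decay.

Fix $w$ and a small $\beta$. Let $v_0=\min w$, and choose $N$ with
$(w/v_0)^{1/N}\leq1+\beta$. Given $v_{j-1}$, choose a very fine periodic net,
and join all pairs of net points at distance at most $2$ by minimizing
geodesics of $v_{j-1}|dx|^2$, periodically. Let $\psi_j:\R^2\to[0,1]$ be
smooth and periodic, equal to $0$ on these geodesics, and equal to $1$ outside
a set of very small measure in the torus. Put
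\[
v_j\doteqdot v_{j-1}(w/v_0)^{\psi_j/N}.
\]
This change is of the kind described above, since it shortens no curve and
does not lengthen the chosen geodesics. So $v_N|dx|^2$ satisfies $(G_\delta)$.
On the other hand $\min w\leq v_N\leq\max w$, and $v_N$ is as close to $w$ in
$L^1$ of the torus as we wish. The Ricci flow $\partial_tv=\Delta\log v$
preserves these bounds and is an $L^1$ contraction. By interior estimates the
flow of $v_N$ is as close as we wish, smoothly, to the flow of $w$ at any
given positive time. Hence it has $\sup t|\Rm|>\alpha$.

\vskip .1cm
\textbf{Example 2}. {\em For all $\delta>0$ and $\Lambda\geq1$ there is a
smooth metric on $\R^2$, Euclidean outside a compact set, which satisfies
$(V_\delta)$ and $(G_\delta)$ on all balls, and admits no map $\Phi$ into a
Hilbert space with $d(z,w)\leq|\Phi(z)-\Phi(w)|\leq\Lambda d(z,w)$.}

The idea is due to Laakso \cite{La}. Fix $0<\lambda\ll\beta\ll1$. Let $b$ be
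smooth, odd and $2$-periodic, zero near the integers, with $0\leq b\leq1$ on
$[0,1]$ and $\int_0^1b=\frac12$. Let $c:\R\to[-1,1]$ be smooth and odd,
supported in $[-1,1]$, and equal to $1$ on $[\lambda,\frac12]$.

Given a metric $g$ and a finite family $\Gamma$ of disjoint smooth arcs, we
define $g'$ and $\Gamma'$ as follows. Near an arc of length $\ell$ write
$g=A^2dx^2+dy^2$ in Fermi coordinates, where $A=1+O(|y|)$. Choose a small
$h>0$ such that $\ell/h$ is an even integer, and for $0\leq x\leq\ell$ let
\[
g'\doteqdot A^2dx^2+\big(dy-\beta\,b(x/h)\,c(y/h)\,dx\big)^2 .
\]
The area form is unchanged. As $h\to0$, $d_{g'}\to d_g$ uniformly. For the
upper bound use curves transverse to the arcs. For the lower bound use the map
$(x,y)\mapsto(x,y-\kappa\max\{-h,\min\{y,h\}\})$, where $\kappa$ is a fixed
cutoff function equal to $1$ near the arc. It moves points by at most $h$ and
is $(1+O(h))$-Lipschitz from $g'$ to $g$. The two curves
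$y=\pm h(\lambda+\beta\int_0^{x/h}b)$ have $g'$-length element $A\,dx$. Let
$\Gamma'$ consist of their parts over the intervals
$[(k+\lambda)h,(k+1-\lambda)h]$, for integers $0\leq k<\ell/h$.

Start from the Euclidean metric and a unit segment, and do this $N$ times. Let
$h$ decrease so fast that the distances at each stage are changed by less than
$\lambda h$ in all later stages together. For small $\beta$ we can arrange
that the final metric satisfies $(V_\delta)$ and $(G_\delta)$.

Suppose $\Phi$ exists. The {\em stretch} of an arc is the distance between the
images of its ends, divided by its length at its own stage. It is at most
$2\Lambda$. If an arc of $\Gamma$ has stretch $s$, then for some even $k$ the
images of $(kh,0)$ and $((k+2)h,0)$ are at least $2hs$ apart. The images of
the two points of the new curves over $x=(k+1)h$ are at least $\beta h/4$
apart. These pairs are the diagonals of a quadrilateral. In a Hilbert space
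the squares of the diagonals sum to at most the squares of the sides, so some
side has length at least $h(s^2+\beta^2/64)^{1/2}$. Hence some arc of
$\Gamma'$ has stretch at least $(s^2+\beta^2/64)^{1/2}-C\Lambda\lambda$. If
$\lambda$ is small, the square of the largest stretch grows by at least
$\beta^2/100$ at each stage. This is impossible for
$N>400\Lambda^2/\beta^2$.

\vskip .1cm
We end with two questions which are not settled here. Is the flow in Theorem
\ref{thm metric} unique when $\theta(r)\to0$? And can $(I_\delta)$ in Theorem
\ref{thm main} be weakened to its consequence
$\Vol B(x,r)\geq(1-\delta)\omega_nr^n$, so that only volumes of balls remain
in the hypotheses?

\end{document}
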